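\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\let\eps=\varepsilon
\def\R{\mathbb R}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\dv{\operatorname{div}}
\def\osc{\operatorname*{osc}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Finite time blow-up for a mixture of two viscous gases in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional compressible Navier-Stokes equations with constant viscosity coefficients and pressure $a\rho^\gamma$, where $a$ is carried by the flow. For every $\gamma>1$ and all viscosities, we construct a bounded initial density and a smooth initial velocity for which the density becomes infinite in finite time. The coefficient $a$ takes only two positive values, of large ratio. The fluid is thus a mixture of two isentropic gases, with bounded entropy.

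The same data generate a global solution if the bulk viscosity is increased enough. For this system, therefore, no largeness condition on the viscosity that is independent of the data can ensure global regularity.
\end{abstract}
\maketitle

\section*{Introduction}

In the plane, viscosity prevents an incompressible fluid from developing singularities, however large the data. Whether it does the same for a gas is a long-standing question. Danchin and Mucha \cite{DM} gave a positive answer for arbitrary bounded (``ripped'') densities, provided the bulk viscosity exceeds a threshold \emph{depending on the data}. It is natural to ask whether that restriction reflects the method or the equations.

We show that it reflects the equations once the fluid is allowed to consist of two gases rather than one. Our conclusions are the following:
\begin{itemize}
\item for every adiabatic exponent $\gamma>1$ and all constant viscosities, a planar flow with bounded initial density and smooth initial velocity can implode in finite time;
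\item this happens without force or boundary, with finite mass and energy, and with a pressure that stays between two positive multiples of $\rho^\gamma$;
\item for the same data, a large enough bulk viscosity restores global existence.
\end{itemize}
We do \emph{not} settle the case of a single isentropic gas, since the contrast between the two gases is essential to the construction. Our result does show that a proof of global regularity in that case would have to use the constancy of the entropy, and not only its boundedness.

\section{The results}

We consider the Navier-Stokes system with entropy transport in $\R^2$:
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\rho_t+\dv(\rho v)=0,\qquad a_t+v\cdot\nabla a=0,\\[1ex]
(\rho v)_t+\dv(\rho v\otimes v)-\mu\Delta v-(\lambda+\mu)\nabla\dv v+\nabla P=0,\qquad P=a\rho^\gamma .
\end{array}\right.
\end{equation}
Here $\gamma>1$, $\mu>0$ and $\nu:=\lambda+2\mu>0$. For constant $a$, this is the isentropic system. If $a$ takes two values, it describes two immiscible gases with the same viscosities.

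Global weak solutions go back to Lions \cite{Lions}; for variable $a$, see Maltese et al.\ \cite{M+}. Planar solutions with bounded density exist globally for large data in two regimes. In the first, $\lambda$ grows with the density, as in the work of Vaigant and Kazhikhov \cite{VK}; linear growth was recently shown to suffice \cite{FHL}. In the second, $\nu$ is large in terms of the data \cite{DM}. Uniqueness in that regime was conjectured in \cite{DM} and proved by Pescatore and Violini \cite{PV}.

On the side of singularities, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} constructed implosions in dimension three, for some $\gamma$, by treating viscosity as a perturbation of an Euler flow. In dimension two, solutions may lose smoothness because of a vacuum region. This is the mechanism of Xin \cite{Xin} and, for magnetohydrodynamics, of Huang, Xin and Yan \cite{HXY} and of Gu and Huang \cite{GH}. These arguments do not show that the density becomes unbounded.

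We work with radial flows, $v=u(t,|x|)x/|x|$. The data are radial, $v_0$ is in $C_c^\infty$, the functions $\rho_0$ and $a_0>0$ are bounded, and
\begin{equation}\label{data}
\rho_0>0\ \hbox{ a.e.\ in a disc},\qquad\rho_0=0\ \hbox{ outside},\qquad S_0:=\int_{\R^2}\frac{\rho_0}{|x|^2}\,dx<\infty .
\end{equation}
Set $\dot v:=v_t+v\cdot\nabla v$ and $G:=\nu\dv v-P$. A radial solution is called \emph{regular} on $[0,T)$ if, for all $T'<T$,
$$
\rho\in L_\infty(0,T';L_\infty),\quad \nabla v\in L_\infty(0,T';L_2)\cap L_2(0,T';L_\infty),\quad \sqrt\rho\,\dot v,\ \nabla G\in L_2(0,T';L_2).
$$
Such data generate a unique maximal regular radial solution (Proposition \ref{p:local}). It satisfies the energy balance
$$
E(t)+\nu\int_0^t\|\dv v\|_2^2\,dt'=E_0,\qquad E:=\int_{\R^2}\Bigl(\frac12\rho|v|^2+\frac P{\gamma-1}\Bigr)dx .
$$

\begin{thm}\label{t:main}
Let $\gamma>1$. There exists $\Lambda>1$, depending only on $\gamma$, with the following property. For all $\mu,\nu>0$ and all $a_+>a_->0$ with $a_+\ge\Lambda a_-$, there are data as above, with $a_0$ valued in $\{a_-,a_+\}$, whose regular solution has a finite lifespan $T$ and satisfies
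$$
\limsup_{t\to T}\,(T-t)^{\frac1\gamma}\|\rho(t)\|_\infty>0,\qquad
\limsup_{t\to T}\,(T-t)^{\frac{\gamma-1}{2\gamma}}\|v(t)\|_\infty>0 .
$$
\end{thm}

The radial counterpart of the theorem of \cite{DM} holds for the same class of data.

\begin{prop}\label{p:global}
There is an absolute constant $C$ such that, if $\nu\ge C\sqrt{S_0E_0}$, then the regular solution is global and $\|\rho(t)\|_\infty\le2\|\rho_0\|_\infty$ for all $t\geq0$.
\end{prop}

\begin{rmk}
Theorem \ref{t:main} also gives blow-up for the one-velocity two-fluid model with pressure $a_-\rho_1^\gamma+a_+\rho_2^\gamma$ and total density $\rho_1+\rho_2$. It gives blow-up for planar non-resistive magnetohydrodynamics with a vertical field $B$ and $\gamma=2$ as well, since then $a=1+B^2/(2\rho^2)$.
\end{rmk}

Let us describe the construction. The gas with coefficient $a_-$ forms thin heavy \emph{shells}. They are separated by light \emph{cushions} of the other gas, which act as springs. When a shell hits a slightly lighter one, the latter leaves at a higher speed, with almost all the energy. The idea of concentrating energy through alternating heavy and light layers is due to Zababakhin; see \cite{Zab,KKR} for the physical literature on cumulation.

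Collisions alone are not enough. To overcome viscosity at all scales, the shells must become denser and denser, whereas $\rho_0$ has to be bounded. We therefore repeat a cycle of three phases.

First, a very heavy shell converges over a long distance. All that it encloses is so light that viscosity compresses it uniformly. Second, one cushion builds up enough pressure to push a shell ahead of the uniform motion. Third, that shell hits a stack of shells and starts a long series of collisions. The last shell of the stack is the heavy shell of the next cycle.

The main analytic point is to control the infinitely many inner layers. This is done by a Saint-Venant type inequality (Lemma \ref{l:core}). The cycle has one unstable parameter, the speed, which we fix by shooting.

Section \ref{s:est} contains the estimates for radial flows. In Section \ref{s:blow} we define the data and deduce Theorem \ref{t:main} from a statement about one cycle, which is proved in Section \ref{s:cycle}. The local theory and the study of a model equation are in the appendix.

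\section{Estimates for radial flows}\label{s:est}

\subsection{Lagrangian coordinates}

Radial flows do not depend on $\mu$ once $\nu$ is given. Rescaling $(t,x)$, we may assume $\nu=1$. The change $(\rho,v,a)\mapsto(l^{-2}\rho,\,lv,\,l^{2\gamma}a)(t,x/l)$ then shows that only the ratio $a_+/a_-$ matters.

We label the particles by $\zeta=|x|^2/2\in(0,Z)$ at time $0$, and let $r(t,\zeta)$ be their radius. Set
$$
A:=\frac{r^2}2,\quad J:=A_\zeta,\quad u:=r_t,\quad\omega:=\frac ur,\quad D:=\frac{J_t}J,\quad dm:=\rho_0\,d\zeta .
$$
Then $\rho=\rho_0/J$, $P=P_0J^{-\gamma}$ and $D=\dv v$. With $\pi:=P-D=-G$, System \eqref{NS} reads
\begin{equation}\label{lag}
\rho_0u_t=-r\pi_\zeta,\qquad\pi(t,Z)=0,\qquad A(t,0)=0 .
\end{equation}
Outside the gas, $v$ is a multiple of $x/|x|^2$.

Let $\Pi:=\int_0^t\pi\,dt'$. Since $u_t/r=\omega_t+\omega^2$, we have the radial form of the classical identities of Kazhikhov and Shelukhin \cite{KS}:
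\begin{gather}
\Pi(t,\zeta)-\Pi(t,\zeta')=\int_\zeta^{\zeta'}\Bigl([\omega]_0^t+\int_0^t\omega^2dt'\Bigr)dm,\qquad\log J=\int_0^tP\,dt'-\Pi,\label{Pi}\\
J^\gamma(t)=J^\gamma(s)\,e^{-\gamma(\Pi(t)-\Pi(s))}+\gamma P_0\int_s^te^{-\gamma(\Pi(t)-\Pi(t'))}dt'.\label{J}
\end{gather}
Define the enclosed mass, kinetic energy, dissipation and total energy by
$$
m(\zeta):=\int_0^\zeta dm,\quad K:=\frac12\int_0^\zeta u^2dm,\quad\cD:=\int_0^\zeta D^2J\,d\zeta,\quad\cE:=K+\int_0^\zeta\frac{PJ}{\gamma-1}\,d\zeta .
$$
Multiplying \eqref{lag} by $u$, and applying the Cauchy-Schwarz inequality to $A_t=\int_0^\zeta DJ$, we get
\begin{equation}\label{en}
K_t+\cD=-\pi A_t+\int_0^\zeta PDJ\,d\zeta,\qquad A_t^2\le A\cD,\qquad u^2\le\frac\cD2,\qquad K\le\frac{m\cD}4\cdotp
\end{equation}

\begin{prop}\label{p:local}
There is a unique maximal regular radial solution. If its lifespan is finite, then $\log J$ is unbounded. On time intervals where $\log J$ is bounded, $r$ and $u$ depend continuously on $v_0\in C^1$, in $C_t(L_2(dm))$.
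\end{prop}

The proof is in Appendix \ref{a:local}.

\begin{proof}[Proof of Proposition \ref{p:global}]
For general $\nu$ we have $\pi=P-\nu D$, hence $\nu\log J\ge-\Pi$. As long as $J\ge1/2$ we have $r^2\ge\zeta$. Then \eqref{Pi}, \eqref{en} and the energy balance give
$$|\Pi|\le C\sqrt{S_0E_0}+CS_0E_0/\nu\le\nu/2 .$$
Thus $J\ge e^{-1/2}>1/2$ for all time. The pressure is then bounded, so that $\log J$ is bounded on finite intervals.
\end{proof}

\subsection{A light core is compressed uniformly}

Fix $\sigma:=1/100$ and set
$$
\bar P(t,\zeta):=\|P_0\|_{L_\infty(0,\zeta)}\Bigl(\frac A\zeta\Bigr)^{-\gamma},\qquad
Y(t,\zeta):=\sup_{[0,t]}\frac KA+\int_0^t\Bigl(\frac\cD A+\bar P^2\Bigr)dt'.
$$

\begin{lem}\label{l:core}
There are $\eta,C>0$, depending only on $\gamma$, such that the following holds. Assume that $u|_{t=0}=0$ and $m(\zeta)\le m_*(\zeta/\zeta_*)^{2\sigma}$ on $(0,\zeta_*)$. Set $Y_*:=Y(t,\zeta_*)$ and $I_*:=\int_0^t\bar P(t',\zeta_*)dt'$. If $m_*Y_*+I_*\le\eta$, then
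\begin{equation}\label{core1}
Y(t,\zeta)\le C(\zeta_*/\zeta)^\sigma\,Y_*\qquad\hbox{for }\ \zeta\le\zeta_*,
\end{equation}
and, at all times up to $t$,
\begin{equation}\label{core2}
\osc_{(0,\zeta_*)}\Pi\le C\sqrt{m_*Y_*},\qquad\osc_{(0,\zeta_*)}\log J\le C\bigl(\sqrt{m_*Y_*}+I_*\bigr).
\end{equation}
\end{lem}

\begin{proof}
By continuity, we may assume that $\osc\log J\le\eta_1$ up to time $t$, with $\eta_1$ small and $\eta\ll\eta_1^2$. Then $A\le e^{\eta_1}\zeta J$ and $P\le C\bar P(\cdot,\zeta_*)$. By \eqref{en},
$$
K_t+\Bigl(\frac12-\eta_1\Bigr)\cD\le\frac{e^{\eta_1}}2\,\zeta D^2J+\frac C{\eta_1}\bar P(\cdot,\zeta_*)^2A .
$$
Let $A_*:=A(\cdot,\zeta_*)$, $H(\zeta):=\int_0^t\cD/A_*\,dt'$ and $K^\sharp(\zeta):=\sup_{[0,t]}K/A_*$. Divide the inequality by $A_*$ and integrate in time. The derivative of the weight contributes at most
\begin{equation}\label{cubic}
\int_0^t\frac{|A_*'|}{A_*}\frac K{A_*}\,dt'\le\sqrt{Y_*}\,\sqrt{K^\sharp m_*H}\le\sqrt\eta\,(K^\sharp+H).
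\end{equation}
Since $H'=\int_0^tD^2J/A_*\,dt'$, we obtain, for $\eta_1$ small enough,
$$
H\le(1+\sigma)\zeta H'+CY_*\zeta/\zeta_*,\qquad K^\sharp\le C\zeta H'+CY_*\zeta/\zeta_* .
$$
Integrating the first inequality from $\zeta$ to $\zeta_*$ gives $H\le CY_*(\zeta/\zeta_*)^{1-\sigma}$. The function $K^\sharp$ is nondecreasing and $K^\sharp(\zeta_*)\le Y_*$. Averaging the second inequality over $(\zeta,2\zeta)$ therefore gives the same bound for $K^\sharp$. This proves \eqref{core1}.

On a dyadic interval $(\zeta/2,\zeta)$, \eqref{en} yields
$$
\int|\omega|\,dm\le C\sqrt{m(\zeta)Y(t,\zeta)},\qquad\iint\omega^2\,dm\,dt'\le Cm(\zeta)Y(t,\zeta).
$$
Moreover $m(\zeta)Y(t,\zeta)\le Cm_*Y_*(\zeta/\zeta_*)^\sigma$. Summing in \eqref{Pi} gives \eqref{core2}, which improves the assumption on $\osc\log J$.
\end{proof}

\section{The proof of blow-up}\label{s:blow}

\subsection{The parameters}

The second phase of the cycle is governed by the following system, where $0<f\le1$ and $'=-d/d\tau$:
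\begin{equation}\label{model}
\psi'=\frac W{\tau^2},\qquad W'=-\frac{2W}{1-\psi^2}-\tau^2\psi\Bigl(\frac43f^2\tau^2(1-\psi^2)\Bigr)^{-\gamma}.
\end{equation}

\begin{lem}\label{l:model}
Consider the solutions of \eqref{model} with $\psi\to1/2$ and $W=O(\tau^{2-2\gamma})$ as $\tau\to\infty$. For each of them, $\psi$ first vanishes at some $\tau_*>0$. Set $V:=f|W(\tau_*)|/\tau_*$. There are $f_*\in(0,1)$ and $c_0>0$, depending only on $\gamma$, such that:
\begin{itemize}
\item $\tau_*$ and $V$ lie in a fixed compact subset of $(0,\infty)$ for $f\in[f_*,1]$;
\item $V\ge c_0$ if $f=1$, and $V\le c_0f_*/4$ if $f=f_*$.
\end{itemize}
\end{lem}

The proof is in Appendix \ref{a:model}.

For $\theta<1$, let $g:=2/(1+\theta)$ be the gain of speed in an elastic collision with mass ratio $\theta$. Since $(2\gamma-1)/(\gamma-1)>2$, we have $\theta g^{(2\gamma-1)/(\gamma-1)}>1$ for $\theta$ close to $1$. Fix such a $\theta>1/2$, and then $\kappa,q,\varrho<1$ with
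$$
\max\bigl(\theta,g^{-\frac\gamma{\gamma-1}}\bigr)<\kappa<\theta g,\qquad q>\kappa^{-2}g^{-\frac{2\gamma}{\gamma-1}},\qquad\varrho>\max\Bigl(\sqrt q,\ \frac\kappa{\theta g},\ \theta\kappa^{-2\sigma}\Bigr).
$$
As $\theta g^2<1$, we also have $\kappa<1/g$ and $\kappa^2<\theta$.

Three more parameters are chosen in the following order: $\beta$ small, an integer $n$ large, and $\eps$ small. Put
$$L:=\beta^{-1/100},\qquad R:=\beta^{-1/10},\qquad T_*:=R/f_*,\qquad b:=\frac{\gamma+1}{2\gamma}\cdotp$$
The relative radii and the masses of one generation of shells are
\begin{gather*}
x_0=\tfrac12,\quad x_1=\beta,\quad x_2=\tfrac\beta2,\quad x_j=\tfrac\beta8\kappa^{j-3}\quad(3\le j\le n),\\
m_0=1,\quad m_1=L,\quad m_j=\beta^{1/2}\theta^{j-2}\quad(2\le j\le n).
\end{gather*}
The ratio $\alpha$ between the time scales of two successive cycles is defined by
\begin{equation}\label{alpha}
\alpha^{b-1}=\frac{c_0}2\prod_{j=1}^n\frac{2m_{j-1}}{m_{j-1}+m_j}\cdotp
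\end{equation}
Thus $\alpha^{1/n}\to g^{-2\gamma/(\gamma-1)}$ as $n\to\infty$. For large $n$ it follows that
\begin{equation}\label{sep}
\alpha/x_n^2\le\beta^{10}q^n,\qquad M:=m_n/\alpha\to\infty,\qquad R':=x_n\alpha^{-b}\to\infty .
\end{equation}

\subsection{The data}

Set $\varpi_{-1}:=(3/8)^\gamma$ and $\varpi_j:=(\beta^{10}q^jx_j^2)^\gamma$ for $0\le j<n$. Extend the sequences to all $j\ge-3$ by
$$m_{j+n+1}=\alpha m_j,\qquad\varpi_{j+n+1}=\alpha^\gamma\varpi_j .$$
In particular $m_{-1}=M$. The initial radii are
$$R_{-3}=2R',\quad R_{-2}=R',\quad R_{-1}=R,\quad R_j=x_jR\ \ (0\le j\le n),\quad R_{j+n+1}=x_nR_j\ \ (j\ge0).$$

\emph{Shell $j$} is the annulus $R_j\le|x|\le(1+\eps)R_j$. It has constant initial density, mass $m_j$ for the measure $dm$, and $a_0=\eps^{2\gamma}$. \emph{Cushion $j$} is the annulus between shells $j$ and $j+1$. It has constant initial density, mass $\eps\varpi_j^{1/\gamma}$, and $a_0=\eps^{-\gamma}$. There is no gas outside shell $-3$.

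From one generation to the next, the initial density is multiplied by $\alpha/x_n^2<1$. Hence $\rho_0$ is bounded and satisfies \eqref{data}. The initial velocity is $u=-f\vartheta(|x|)$, where $f\in[f_*,1]$ and $\vartheta$ is a fixed smooth cut-off, equal to $1$ on shell $-1$ and supported in $(3R/4,2R)$.

We denote by $r_j$ the mean radius of shell $j$ with respect to $dm$, and set $\omega_j:=r_j'/r_j$. Its outer label is $\zeta_j$, and we write $Y_j:=Y(\cdot,\zeta_j)$ and $\bar P_j:=\bar P(\cdot,\zeta_j)$. The \emph{area} of a layer is $\int J\,d\zeta$ over that layer. The area of cushion $j$ is $\Sigma_j$. Where $J$ is uniform in that cushion, its pressure is
$$P_j:=\varpi_j\Sigma_j^{-\gamma}.$$

\subsection{The induction}

System \eqref{lag} is invariant, with the same $a$, if times and masses are divided by $\alpha^k$ and lengths by $\alpha^{kb}$. If we also shift the indices by $k(n+1)$, the sequences $m_j$ and $\varpi_j$ are unchanged. We call these the \emph{units of order $k$}.

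A time $t_0$ is \emph{admissible of order $k$, with speed $f$}, if the following conditions hold at $t_0$ in those units. The constant $C_1$ will depend only on $\gamma$.
\begin{enumerate}
\item[(H1)] $|r_{-1}-R|\le\sqrt\eps$, \ $r_{-1}'=-f$, \ and $|r_0/r_{-1}-1/2|\le\beta^{1/50}$.
\item[(H2)] Shells $-3,-2,-1$ have area at most $\sqrt\eps$ and pressure at most $1$. On each of the cushions $-3,-2,-1$, $\osc\log J\le\eps^{1/4}$. The ratios $\Sigma_{-3}/R'^2$ and $\Sigma_{-2}/R'^2$ lie in $[1/C_1,C_1]$.
\item[(H3)] $Y_0(t_0)\le C_1/R$ \ and \ $\int_0^{t_0}A(t,\zeta_0)^{-\gamma}dt\le1$.
\item[(H4)] On the part of $[t_0,t_0+T_*]$ where the solution exists,
$$\sup\cE(\cdot,\zeta_{-3})+\int\cD(\cdot,\zeta_{-3})\,dt\le2M\alpha^{-1/\gamma}.$$
\end{enumerate}
The initial time is admissible of order $0$, with (H4) following from the energy balance.

\begin{prop}\label{p:cycle}
Let $\beta$ be small, then $n$ large, then $\eps$ small, depending only on $\gamma$. Let $t_0$ be admissible of order $k$ with speed $f\in[f_*,1]$, and use the units of order $k$. Then the solution exists beyond the first time $t^+>t_0$ at which $r_n=\alpha^bR$, and $1\le t^+-t_0\le T_*$. The time $t^+$ is admissible of order $k+1$, with a speed $f^+>0$. Furthermore, $f^+>1$ if $f=1$, and $f^+<f_*$ if $f=f_*$.
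\end{prop}

\begin{proof}[Proof of Theorem \ref{t:main}]
The ratio $a_+/a_-=\eps^{-3\gamma}$ may be any large number. Let $I_0:=[f_*,1]$ be the range of the initial speed.

Suppose that $I_k$ is a closed interval of initial speeds for which Proposition \ref{p:cycle} has produced admissible times $0=t_0<\dots<t_k$, with speeds $f_0,\dots,f_k$ in $[f_*,1]$. Suppose also that $t_k$ and $f_k$ are continuous on $I_k$, and that $f_k$ takes the values $f_*$ and $1$ at the two endpoints.

Proposition \ref{p:cycle} defines $t_{k+1}$ and $f_{k+1}$ on $I_k$. Its proof bounds $\log J$ uniformly up to $t_{k+1}$, and the crossing that defines $t_{k+1}$ is transversal. By Proposition \ref{p:local}, both functions are thus continuous. Now $f_{k+1}<f_*$ at one endpoint and $f_{k+1}>1$ at the other. So $I_k$ contains an interval $I_{k+1}$ with the same properties at order $k+1$.

Take an initial speed in $\bigcap_kI_k$. In the original units, $\alpha^k\le t_{k+1}-t_k\le T_*\alpha^k$, so $t_k$ tends to a finite $T$ with $T-t_k\ge\alpha^k$. At time $t_k$, a mass at least $\alpha^k$ lies within radius $2R\alpha^{kb}$, and a shell has speed at least $f_*\alpha^{k(b-1)}$. As $2b-1=1/\gamma$, the theorem follows.
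\end{proof}

\section{The proof of Proposition \ref{p:cycle}}\label{s:cycle}

We fix $\beta$ and $n$, take any sequence $\eps\to0$ (with $k$, $t_0$ and $f$ allowed to vary), and prove the conclusion along a subsequence. The notation $o(1)$ refers to that limit. Constants in $O(\eps)$, $O(\sqrt\eps)$ and in the word ``bounded'' in Step 1 may depend on $\beta$ and $n$. Those in $\lesssim$ and $\asymp$ may not.

We shall use two properties of the data, which follow from $\theta\le\kappa$ and \eqref{sep}. First, the assumption of Lemma \ref{l:core} on $m(\zeta)$ holds at $\zeta_*=\zeta_j$ with
\begin{equation}\label{mass}
m_*\lesssim\beta^{-\frac1{20}}\ \ (j=0),\qquad m_*\lesssim\beta^{\frac12}\theta^j\ \ (2\le j\le n),\qquad m_*\lesssim\alpha\beta^{-\frac1{20}}\le\beta^{\frac12}\theta^n\ \ (j=n+1).
\end{equation}
Second,
\begin{equation}\label{pres}
\bar P_j\lesssim\Bigl(\frac{\beta^{10}q^jx_j^2}{A(\cdot,\zeta_j)}\Bigr)^\gamma\quad(0\le j\le n),\qquad\bar P_{n+1}\lesssim\Bigl(\frac\alpha{A(\cdot,\zeta_{n+1})}\Bigr)^\gamma .
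\end{equation}
By (H3), Lemma \ref{l:core} applies at $\zeta_0$ up to time $t_0$. It gives
\begin{equation}\label{start}
\osc_{(0,\zeta_0)}\log J\lesssim\beta^{1/40},\qquad Y_1(t_0)+Y_2(t_0)\lesssim\beta^{-2\sigma}/R .
\end{equation}
It also gives $\int_0^t\bar P_j\lesssim\beta^9q^j$, as long as $r_j\gtrsim x_j$ on $[t_0,t]$. This makes the pressure terms of the lemma negligible for a shell that has not yet been hit.

At time $t_0$, shells $0,\dots,n$ have area $O(\eps)$ and pressure $o(1)$. Cushions $0,\dots,n$ have mass $O(\eps)$, so \eqref{Pi}, \eqref{J} and \eqref{core1} give $\osc\log J=O(\sqrt\eps)$ on each of them.

\subsection*{Step 1: the limit system}

Let $[t_0,T^\eps]$ be the largest interval, with $T^\eps\le\min(t^+,t_0+T_*)$, on which
\begin{equation}\label{boot}
A(\cdot,\zeta_{n+1})\ge c',\qquad c'\le\Sigma_j\le1/c'\quad(-3\le j\le n),\qquad\osc_{(0,\zeta_{n+1})}\log J\le1 .
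\end{equation}
Here $c'=c'(\beta,n)>0$ is small. Under \eqref{boot}, the energy balance, \eqref{Pi} and \eqref{J} bound $\log J$ on $(0,Z)$. So the solution extends beyond $T^\eps$.

The bounds of Steps 2 to 5 do not involve $c'$. They show that \eqref{boot} holds strictly once $c'$ is small enough, and that $r_n$ reaches $\alpha^bR$ before $t_0+T_*$. Hence $T^\eps=t^+$ in the end.

By (H4) and \eqref{Pi}, $\Pi-\Pi(t_0)$ varies by $O(\sqrt\eps)$ across each of the cushions $-3,\dots,n$, and by a bounded amount across each of the shells $-3,\dots,n$. By \eqref{J}, $\osc\log J$ grows by at most $O(\sqrt\eps)$ in those cushions. There we have
$$P=P_j(1+o(1)),\qquad\Pi-\Pi(t_0)=\int_{t_0}^tP_j\,dt'-[\log\Sigma_j]_{t_0}^t+o(1).$$
It follows that $\Pi-\Pi(t_0)$ is bounded in the shells. Their area and pressure thus change by bounded factors.

The radii are bounded in $H^1$ in time by \eqref{en}. We translate time so that $t_0$ is fixed and extract a subsequence along which they converge uniformly. In a shell, $A_t$ varies by at most $(\hbox{area}\cdot\cD)^{1/2}$. Hence $u-r_j'\to0$ in $L_2$ in time, uniformly on shell $j$.

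Now write \eqref{Pi} across shell $j$, for $-2\le j\le n$. It shows that $r_j'$ converges uniformly, and that the limits, denoted by the same letters, satisfy
\begin{equation}\label{ode}
m_jr_j''=r_j(\pi_j-\pi_{j-1}),\qquad\pi_j:=P_j-\frac{\Sigma_j'}{\Sigma_j},\qquad\Sigma_j=\frac{r_j^2-r_{j+1}^2}2\cdotp
\end{equation}
Integrating by parts, we get the following \emph{free flight estimate}. On an interval where $\int(P_{j-1}+P_j)\lesssim\ell$ and $|\log\Sigma_{j-1}|+|\log\Sigma_j|\lesssim\ell$,
\begin{equation}\label{free}
m_j\osc r_j'\lesssim\ell\,\Bigl(\sup r_j+\int|r_j'|\,dt\Bigr).
\end{equation}

We also need the energy flux through cushion $j$, for $-2\le j\le n$. Average \eqref{en} over the labels of that cushion. Let $\tilde K$ be the average of $K$, and let $A_o$ and $A_i$ be the values of $A$ on its outer and inner edges. We claim that
\begin{equation}\label{flux}
\tilde K_t+\cD(\cdot,\zeta_{j+1})\le\int_0^{\zeta_{j+1}}PDJ\,d\zeta+\Bigl(\frac{r_jr_j'}{\Sigma_j}-P_j\Bigr)A_i'+e,
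\end{equation}
where $\int_{t_0}^t\chi e\,dt'\to0$ uniformly in $t$, for any uniformly convergent continuous weights $\chi$.

Indeed, $J$ is uniform in the cushion up to a factor $1+o(1)$. So, up to $o(1)$ in $L_1$, the average of $DA_t$ is $(A_o'^2-A_i'^2)/(2\Sigma_j)$, and the pressure terms coming from the cushion add up to $-P_jA_i'$. The dissipation in the cushion is $\int\phi D^2J$, where $\phi$ is affine, equal to $1$ on the inner edge and $0$ on the outer one. With $\bar D:=A_o'/\Sigma_j$,
$$
\int\phi D^2J\ge2\bar D\,\partial_t\!\int\phi J-\bar D^2\int\phi J=\frac{A_o'^2}{2\Sigma_j}-\frac{A_o'A_i'}{\Sigma_j}-e .
$$
Here we used that $\int\phi J-\Sigma_j/2\to0$ weakly in $H^1$ in time, while $\bar D$ converges strongly in $L_2$. This proves \eqref{flux}.

Suppose now that $1\le j\le n$ and that $1/5\le r_{j+1}/r_j\le(1+\kappa)/2$ on $[t_1,t_2]$. Divide \eqref{flux} by $A_i$, and use \eqref{en} and \eqref{cubic}. The kinetic energy of the cushion is $o(1)$ in $L_2$ in time. So, as long as Lemma \ref{l:core} applies at $\zeta_{j+1}$,
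\begin{equation}\label{cacc}
Y_{j+1}(t_2)\lesssim Y_j(t_1)+Y_{j+1}(t_1)+\int_{t_1}^{t_2}\bigl(\omega_j^2+P_j^2+\bar P_{j+1}^2\bigr)dt+o(1).
\end{equation}
In Steps 2 to 4 we work with the limit system, and $Y_j$ stands for the upper limit as $\eps\to0$.

\subsection*{Step 2: the outer shells}

By (H4), $|r_{-3}'|+|r_{-2}'|\lesssim\alpha^{-1/(2\gamma)}=R'\sqrt\alpha/x_n$. In view of \eqref{sep}, the areas $\Sigma_{-3}$ and $\Sigma_{-2}$ stay comparable to $R'^2$, and
\begin{equation}\label{back}
|r_{-2}r_{-2}'|/\Sigma_{-2}+P_{-2}\to0\qquad\hbox{as }\ n\to\infty .
\end{equation}
Set $\tau:=R/f-(t-t_0)$. We shall see that $\tau\gtrsim1$ and $r_0\le\frac23f\tau$ throughout, and that $r_0'$ is bounded independently of $n$. Since $m_{-1}=M\to\infty$, \eqref{ode} gives, for large $n$,
$$|r_{-1}-f\tau|+|r_{-1}'+f|\le\beta^{10}.$$

\subsection*{Step 3: the first impact}

Put $h_j:=\beta^5q^j$ and $\ell_j:=j+\log(1/\beta)$. For $1\le j\le n$, let $s_j$ be the first time at which $\Sigma_{j-1}=h_jx_j^2$. We call it the beginning of \emph{collision $j$}. Note that $P_{j-1}\lesssim1$ whenever $\Sigma_{j-1}\gtrsim h_jx_j^2$.

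Define
$$\psi:=\frac{r_0}{f\tau},\qquad\psi_1:=\frac{r_1}{\beta f\tau},\qquad W:=\tau^2\psi',\qquad W_1:=\tau^2\psi_1'.$$
Fix a small $\delta>0$. We argue by continuity on an interval where $\delta\le\psi\le2/3$, $1/2\le\psi_1\le2$ and $\tau\gtrsim1$, where $\omega_0$ and $\omega_1$ are bounded, and where $\int\omega_1^2\lesssim1$. Constants may temporarily depend on $\delta$.

By \eqref{start} and \eqref{cacc}, $Y_2\lesssim1$. Lemma \ref{l:core} at $\zeta_2$ then shows that $\chi_1:=\log(\Sigma_1/r_1^2)$ is constant up to $O(\beta^{1/4})$. From \eqref{ode}, the pair $(\psi,W)$ satisfies \eqref{model} with an error $O(\beta)$ in the second equation, and
$$
LW_1'=-2W_1+2\frac{\psi_1}\psi W-\tau^2\psi_1\chi_1'+O(\beta).
$$
By (H1), (H3) and \eqref{start}, at time $t_0$ we have
$$|\psi-\tfrac12|+|\psi_1-1|\lesssim\beta^{1/50},\qquad\omega_0^2\lesssim1/R,\qquad L\omega_1^2\lesssim\beta^{-2\sigma}/R .$$
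We apply Duhamel's formula and integrate the term with $\chi_1'$ by parts. Since $R^2\beta^{1/4}=\beta^{1/20}$, we get
\begin{align*}
|W|&\lesssim R^{3/2}e^{-2(t-t_0)}+\tau^{2-2\gamma}+\beta,\\
|W_1|&\lesssim\bigl(R^2|\omega_1(t_0)|+R^{3/2}\bigr)e^{-2(t-t_0)/L}+\beta^{1/20}+\frac1L\int_\tau^\infty e^{-2(s-\tau)/L}s^{2-2\gamma}ds .
\end{align*}
The pressure term in the equation for $W$ is negative. So the term $\tau^{2-2\gamma}$ is absent from the upper bound on $W$.

Let $\beta\to0$. The exponential terms change $\psi$ and $\psi_1$ by $O(LR^{-1/2}+L|\omega_1(t_0)|)$, which tends to $0$. The last term in the bound for $W_1$ is $O(\tau^{2-2\gamma})$ and tends to $0$ pointwise, because $\gamma>1$ and $L\to\infty$. Hence $\psi_1\to1$ uniformly, and $W_1\to0$ locally uniformly in $\tau$. Along subsequences, $(\psi,W)$ converges to one of the solutions of Lemma \ref{l:model}. This closes the continuity argument, up to the time when $\psi=\delta$.

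From that time until $s_1$, we write the equation for $r_0$ as
$$
(r_0'+2r_0)'=r_0\,(P_0-\pi_{-1}-\chi_0'),\qquad\chi_0:=\log(1-r_1^2/r_0^2),
$$
where $P_0$ is the pressure of cushion $0$. We have $|\chi_0|\lesssim\ell_1\beta^2/r_0^2$. After an integration by parts, $r_0'$ changes by $O(\delta+\beta\ell_1)$. By \eqref{free}, $\omega_1$ changes by $O(\ell_1/L)$. This part of the motion therefore lasts a time $O(\delta)$.

Taking $\delta$ and then $\beta$ small, and setting $V_0:=-r_0'(s_1)$, we conclude that at time $s_1$
\begin{equation}\label{first}
\tau\asymp1,\qquad V_0\asymp1,\qquad r_1\asymp\beta,\qquad|r_1'|\lesssim\beta,\qquad Y_2\lesssim1,
\end{equation}
and that
\begin{equation}\label{sign}
V_0\ge0.9\,c_0\ \hbox{ if }f=1,\qquad V_0\le0.3\,c_0f_*\ \hbox{ if }f=f_* .
\end{equation}

\subsection*{Step 4: the cascade}

Define $V_j:=2m_{j-1}V_{j-1}/(m_{j-1}+m_j)$ and $\delta_j:=\beta^{1/8}\varrho^{j/2}$. The choice of the parameters ensures that, for $1\le j\le n$,
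\begin{equation}\label{small}
e_j:=\ell_j^2\Bigl(\frac{x_j}{m_jV_j}+\sqrt{h_j}\Bigr)\lesssim\beta^{0.45}\varrho^j,\qquad\hbox{whence}\quad L^2e_j\ll\delta_j^2 .
\end{equation}
We prove by induction on $j$ that, at time $s_j$,
\begin{equation}\label{ind}
r_{j-1}'\simeq-V_{j-1},\qquad r_j\simeq\frac{r_1(s_1)}\beta\,x_j,\qquad|r_j'|\le\delta_j^2V_j,\qquad y_j:=\beta^{1/2}\theta^jY_{j+1}\le\delta_j^2 .
\end{equation}
Here $\simeq$ means equality up to a factor $\exp O(\delta_1+\dots+\delta_j)$, which is $1+O(\beta^{1/8})$. For $j=1$ this is \eqref{first}. The estimates (a)--(c) below are propagated together, by continuity in time. Each uses only the bounds that the others provide on neighboring radii, speeds and areas.

\smallskip\noindent\emph{(a) Shells that have not been hit.}
Let $j\ge2$ and $i:=\max(1,j-N)$, where $N$ is a large constant. The interval $[s_i,s_j]$ has length at most $C_Nx_j/V_j$. By \eqref{core1} at $\zeta_{i+1}$,
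$$Y_j(s_i)+Y_{j+1}(s_i)\lesssim\kappa^{-2\sigma(j-i)}Y_{i+1}(s_i).$$
In particular $m_j|r_j'(s_i)|\lesssim x_j$. The free flight estimate then gives $|r_j'|\lesssim\ell_jx_j/m_j$ on $[s_i,s_j]$. So $r_j$ changes by a factor $1+O(C_Ne_j)$, the third bound in \eqref{ind} holds, and $m_j\int_{s_i}^{s_j}\omega_j^2\le C_Ne_j$. Now \eqref{cacc} yields
$$
y_j\le C(\theta\kappa^{-2\sigma})^{j-i}y_i+C_N\beta^{0.45}\varrho^j .
$$
Choose $N$ with $C(\theta\kappa^{-2\sigma})^N\le\varrho^N/2$. As $y_1\lesssim\beta^{1/2}$, we obtain $y_j\lesssim\beta^{0.45}\varrho^j\ll\delta_j^2$.

Lemma \ref{l:core} thus applies at $\zeta_{j+1}$ until $s_j$, and gives $\osc\log J\lesssim\delta_j$ inside $\zeta_{j+1}$. Its bound on $\Pi$ extends to cushion $j$. For $j<n$ we get
$$r_{j+1}/r_j=(1+O(\delta_j))\,x_{j+1}/x_j\qquad\hbox{on }\ [t_0,s_j],$$
and for $j=n$ the ratio is $1/2+O(\delta_n)$. This justifies the use of \eqref{cacc}, and gives the second relation in \eqref{ind}.

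\smallskip\noindent\emph{(b) Collision $j$.}
Write $x=x_j$, $V=V_{j-1}$, $z=\Sigma_{j-1}$ and $U(z)=\varpi_{j-1}z^{1-\gamma}/(\gamma-1)$. By \eqref{ode},
$$
z''=\Gamma\Bigl(P_{j-1}-\frac{z'}z\Bigr)+F,\qquad\Gamma:=\frac{r_{j-1}^2}{m_{j-1}}+\frac{r_j^2}{m_j}\asymp\frac{x^2V}{m_jV_j},
$$
$$
F:=r_{j-1}'^2-r_j'^2-\frac{r_{j-1}^2}{m_{j-1}}\pi_{j-2}-\frac{r_j^2}{m_j}\pi_j .
$$
We work on an interval starting at $s_j$, of length at most $\sqrt{h_j}\,x/V$, on which $z\le h_jx^2$, $|\log z|\lesssim\ell_j$, and both shells have speed $O(V)$.

On this interval $\log\Gamma$ has variation $O(\sqrt{h_j})$, and $\int(|\pi_{j-2}|+|\pi_j|)\lesssim1$. Indeed, the two neighboring cushions have areas $\gtrsim x^2$, and shells $j-2$ and $j+1$ have speeds $O(LV)$ by (a) and (c). There are two exceptions. For $j=1$, $\pi_{-1}$ is bounded by Step 2. For $j=n$, we use instead $\int\omega_{n+1}^2\lesssim Y_{n+1}\lesssim V/x$, which follows from \eqref{cacc}.

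Consider the increasing function $\xi:=z'(s_j)+\int_{s_j}^t\Gamma P_{j-1}$. Integrating the viscous term by parts, we get $z'=\xi+O(e_jxV)$. Moreover,
$$
\Bigl(\frac{\xi^2}2+\Gamma U(z)\Bigr)'=\xi'(\xi-z')+\Gamma'U(z).
$$
At time $s_j$ we have $-\xi\asymp xV$ and $\Gamma U\lesssim e_j(xV)^2$. So $\xi^2/2+\Gamma U$ is constant up to a relative error $O(e_j)$. This bounds $U(z)$, and hence gives $|\log z|\lesssim\ell_j$.

While $|\xi|\ge|\xi(s_j)|/2$, the area $z$ moves at a rate $\gtrsim xV$. Otherwise,
$$\xi'=(\gamma-1)\Gamma U/z\gtrsim V^2/h_j .$$
Therefore $z$ returns to $h_jx^2$ after a time $O(h_jx/V)$, and $z'$ is then reversed, up to a relative error $O(e_j)$.

Finally, the collision force cancels in
$$(m_{j-1}\omega_{j-1}+m_j\omega_j)'=\pi_j-\pi_{j-2}-m_{j-1}\omega_{j-1}^2-m_j\omega_j^2 .$$
So the mean velocity of the pair changes by $O(e_jV)$. This confirms the assumed bounds, and shows that the collision is elastic up to those errors. Since $V_j\gtrsim V/L$, at the exit time we have
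$$r_j'\simeq-V_j,\qquad r_{j-1}'=-(V_j-V_{j-1})+O\bigl(\beta^{1/8}(V_{j-1}+V_j)\bigr).$$

\smallskip\noindent\emph{(c) Flights.}
For $j<n$, between collisions $j$ and $j+1$, \eqref{free} shows that $r_j'$ changes by $O(e_jV_j)$. This gives the first relation in \eqref{ind} at the next index.

It remains to check that the shells left behind do not collide again. The speeds $V_1,\dots,V_n$ increase. So the time left after $s_{j+1}$, including the last flight of Step 5, is at most
$$(1+O(\beta^{1/8}))\,r_{j+1}(s_{j+1})/V_{j+1}.$$
During that time, by \eqref{free}, shell $j$ keeps its exit velocity up to a small relative error. Until $s_{j+2}$, or until the end if $j=n-1$, the gap $r_j-r_{j+1}$ increases.

After $s_{j+2}$, we have for $j\ge1$, up to errors $O(\beta^{1/8}x_j)$,
$$
r_j\ge\frac{V_j}{V_{j+1}}\,r_{j+1}(s_{j+1}),\qquad r_{j+1}\le\frac{x_{j+2}}{x_{j+1}}\,r_{j+1}(s_{j+1}).
$$
The first ratio exceeds the second by a fixed margin. For $j=1$ they are about $1/2$ and $1/4$, and for $j\ge2$ they are $1/g$ and $\kappa$. Hence $\Sigma_j\gtrsim x_j^2$ from then on.

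Shell $0$ rebounds outwards and remains within radius $O(\beta L)$. The whole motion after $s_1$ lasts a time $O(\beta L)$. This justifies the assumptions of Step 2.

\subsection*{Step 5: the last flight, and the new admissible time}

After collision $n$, assume that $r_n\ge\alpha^bR$, that $r_n'\asymp-V_n$, and that $r_{n+1}/r_n$ is close to $1/2$. By \eqref{alpha}, $V_n=2V_0\alpha^{b-1}/c_0$. As $P_n\asymp\alpha^\gamma r_n^{-2\gamma}$, we get over this flight
$$
\int P_n\,dt\lesssim R^{1-2\gamma},\qquad\int(\omega_n^2+P_n^2)\,dt\lesssim\frac1{\alpha R},\qquad|\log\Sigma_n|\lesssim\ell_n .
$$
By \eqref{free}, $r_n'\simeq-V_n$. By \eqref{cacc}, started at $s_{n-1}$,
$$\alpha Y_{n+1}\lesssim\frac1M+\frac1R\lesssim\frac1R\cdotp$$
The constant here does not depend on $C_1$. In view of \eqref{mass}, Lemma \ref{l:core} applies at $\zeta_{n+1}$ and gives $r_{n+1}/r_n=1/2+O(\beta^{1/40})$. This closes the continuity argument.

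So $r_n$ reaches $\alpha^bR$ transversally, at a time when $\tau\asymp1$. All the quantities in \eqref{boot} have now been bounded independently of $c'$. Thus $T^\eps=t^+$ for small $\eps$, and $1\le t^+-t_0\le T_*-\alpha T_*$. In the units of order $k+1$, the new speed is
$$f^+=\frac{2V_0}{c_0}\bigl(1+O(\beta^{1/8})\bigr).$$
The assertions on $f^+$ follow from \eqref{sign}.

Let us check admissibility at $t^+$. Condition (H1) and the bound on $Y$ in (H3) have just been proved. The integral in (H3), in the new units, is
$$\alpha^\gamma\int_0^{t^+}A(t,\zeta_{n+1})^{-\gamma}dt\lesssim(\alpha/x_n^2)^\gamma(1+T_*)+R^{1-2\gamma}\ll1 .$$
By Step 1, shells $n-2,n-1,n$ have area $O(\eps)$ and pressure $o(1)$. On the cushions with the same indices, $\osc\log J=O(\sqrt\eps)$. By Step 4(c), $\Sigma_{n-2}\asymp\Sigma_{n-1}\asymp x_n^2$. This is (H2), once $C_1$ is fixed large enough.

To prove (H4), use the convergence in $L_2$ of Step 1 to pick a time $t_1\in(t_0,t_0+1)$ at which, along a subsequence, $u-r_j'\to0$ in shells $-1,0,1$ and the kinetic energies of cushions $-2,\dots,1$ tend to $0$. By Steps 2 and 3, the energy enclosed by cushion $-2$ at that time is at most $0.6M$ for large $n$.

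Apply \eqref{flux} with $j=-2$, from $t_1$ until $t^++\alpha T_*$ or the end of the lifespan. Its proof involves only the layers outside shell $-1$. It remains valid beyond $t^+$ as long as $r(\cdot,\zeta_{-1})\asymp1$. By \eqref{back} and \eqref{en}, the flux term is at most $\frac12\cD(\cdot,\zeta_{-1})+1$ for large $n$. Hence
$$
\sup\cE(\cdot,\zeta_{-1})+\int\cD(\cdot,\zeta_{-1})\,dt\le2M .
$$
In particular, after $t^+$ the radius $r(\cdot,\zeta_{-1})$ moves by $O(\sqrt{M\alpha T_*})=O(\sqrt{m_nT_*})$, which is small. So the estimate holds on the whole interval.

Finally, $\zeta_{n-2}<\zeta_{-1}$, and energies are multiplied by $\alpha^{-1/\gamma}$ in the new units. This is (H4), and Proposition \ref{p:cycle} is proved.\qed

\appendix

\section{The local theory}\label{a:local}

We prove Proposition \ref{p:local}. A radial field with bounded divergence is Lipschitz, so \eqref{NS} and \eqref{lag} are equivalent for regular solutions. Let $\mathcal H:=L_2(dm/\zeta)$, and note that $1\in\mathcal H$ by \eqref{data}.

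Take $\tilde D$ with
$$\|\tilde D\|_{L_\infty(0,T;L_2)}+\|\tilde D\|_{L_2(0,T;L_\infty)}\le B,\qquad B^2T\le1 .$$
Set $\tilde J:=\exp\int_0^t\tilde D$, and let $\tilde r$, $\tilde\omega$, $\tilde P$ be the corresponding radius, rate and pressure. We solve by Galerkin's method the linear parabolic problem
$$
\frac{\rho_0}{\tilde r^2}(w_t-\tilde\omega w)=-\pi_\zeta,\qquad\pi=\tilde P-\frac{w_\zeta}{\tilde J},\qquad w(t,0)=\pi(t,Z)=0,\qquad w|_{t=0}=(ru)|_{t=0}.
$$
We have $|w|\le\sqrt\zeta\,\|w_\zeta\|_2$ and $|\tilde\omega|\lesssim\|\tilde D\|_2/\sqrt\zeta$. Testing by $w_t$ therefore gives
\begin{equation}\label{H1}
\frac d{dt}\int\tilde J\pi^2\,d\zeta+c\|w_t\|_{\mathcal H}^2\lesssim\bigl(\|\tilde D\|_\infty+\|\tilde D\|_2^2\bigr)\bigl(1+\|\pi\|_2^2\bigr),
\end{equation}
while $\|\pi\|_\infty\lesssim\|w_t-\tilde\omega w\|_{\mathcal H}$. For $B$ large and $T$ small, the map $\tilde D\mapsto w_\zeta/\tilde J$ thus preserves the above set.

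For two elements of that set, test the difference of the equations by the difference $\delta w$. By Hardy's inequality, the source terms are bounded by a constant times
$$
\|\delta\tilde J\|_2\bigl(1+\|w_\zeta\|_\infty+\|w_t\|_{\mathcal H}\bigr)\|\delta w_\zeta\|_2+\bigl(\|\delta\tilde D\|_2+\|\tilde D\|_\infty\|\delta\tilde J\|_2\bigr)\|\delta w\|_{\mathcal H}+\|\tilde D\|_\infty\|\delta w\|_{\mathcal H}^2 .
$$
Since $\|\delta\tilde J\|_{L_\infty(L_2)}\lesssim\sqrt T\,\|\delta\tilde D\|_{L_2(L_2)}$, the map is a contraction in $L_2(0,T;L_2)$ for small $T$. Its fixed point satisfies $A_t=w$ and solves \eqref{lag}. The same estimate gives uniqueness and continuous dependence.

Suppose now that $\log J$ is bounded. Then $\|D\|_\infty\lesssim1+\|w_t\|_{\mathcal H}+\|\pi\|_2^2$, and \eqref{H1} yields
$$\frac d{dt}\int J\pi^2\,d\zeta\lesssim\bigl(1+\|\pi\|_2^2\bigr)^2 .$$
The energy balance bounds $\int\|\pi\|_2^2\,dt$. By Gronwall's lemma, $\|\pi\|_2$ stays bounded, and the solution can be continued.

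\section{The model equation}\label{a:model}

We prove Lemma \ref{l:model}. Let $Q:=(f\tau)^{-2\gamma}$. By Duhamel's formula from $\tau=\infty$, we have $W<0$, so that $\psi\le1/2$, and $|W|\lesssim\tau^2Q$ for $\tau\ge1$. The function $z:=-\psi'/\psi>0$ satisfies
$$
z'=p-\frac{2z}{1-\psi^2}+\frac{2z}\tau+z^2,\qquad\hbox{with}\quad(3/4)^\gamma Q\le p\le Q .
$$
Once $p\ge9$, we have $z'\ge(p+z^2)/2$. So $z$ blows up within a time $O(p^{-1/2})=O((f\tau)^\gamma)$. Since $\gamma>1$, this happens at some $\tau_*>0$, which is bounded below uniformly for $f\le1$.

For $f$ in a compact subset of $(0,1]$, the bound on $W$ gives $\psi\ge1/4$ for $\tau$ larger than a fixed $\tau^\sharp$. Hence $\tau_*\le\tau^\sharp$ and $|W(\tau^\sharp)|\gtrsim1$. As $|W|'\ge-3|W|$, we deduce that $|W(\tau_*)|\asymp1$. This gives the first assertion and defines $c_0$.

It remains to show that $V/f\to0$ as $f\to0$. Let $\tau_1\asymp1/f$ be defined by $Q(\tau_1)=1/10$. For $\tau\ge\tau_1$ and $z\le1/2$, we have $z'\le Q-z$. Hence $z\le Q$ for $\tau\ge\tau_1$.

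Integrating $z'\ge p-3z$ then gives $\int_{\tau_1}^\infty z\,d\tau\ge c/f-1$, that is, $\psi(\tau_1)\lesssim e^{-c/f}$. By the blow-up estimate above, $\tau_*\gtrsim1/f$. Therefore
$$
|W(\tau_*)|\le\psi(\tau_1)\Bigl(\tau_1^2+\int_{\tau_*}^{\tau_1}\tau^2Q\,d\tau\Bigr)\lesssim f^{-3}e^{-c/f},
$$
which completes the proof.

\end{document}
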